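\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\begin{center}
{\large\bf Long range scattering for the Maxwell-Schr\"odinger system\\[2mm]
with arbitrary subluminal data of finite energy}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the Cauchy problem at infinite initial time in the energy space for the three dimensional Maxwell-Schr\"odinger system in the Coulomb gauge. Every asymptotic state of finite energy which contains no velocity larger than that of light is attained, in the energy norm, by a global weak solution. No smallness, weight, additional regularity or time decay is assumed. The modifying phase is the integral of the potentials along the rays. It can be replaced by an explicit function of the data as soon as the Schr\"odinger state has a moment of some positive order.
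\end{abstract}

\noindent AMS Classification: Primary 35P25. Secondary 35B40, 35Q40.

\noindent Key words: modified wave operators, energy space, Maxwell-Schr\"odinger system.

\section{Introduction}

The subject of this paper is the existence of modified wave operators for the Maxwell-Schr\"odinger system (MS)$_3$, which couples a nonrelativistic charged quantum particle to its own classical electromagnetic field in $\R^{3+1}$. In the Coulomb gauge, with the speed of light equal to one, it reads
\begin{equation}\label{MS}
i\partial_tu=-\tfrac12\Delta_Au+Vu,\qquad \Box A=PJ,\qquad \nabla\cdot A=0 .
\end{equation}
Here $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A^2$, $\Box=\partial_t^2-\Delta$, $P$ is the orthogonal projection on divergence free fields, and
\[
\rho=|u|^2,\qquad J=\im\bar u\nabla_Au,\qquad V=g(\rho)\equiv(4\pi|x|)^{-1}*\rho .
\]
We write $\partial A=(\nabla A,\partial_tA)$. The formally conserved quantities are $\|u\|_2$ and
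\[
E=\tfrac12\big(\|\nabla_Au\|_2^2+\|\partial A\|_2^2+\|\nabla V\|_2^2\big).
\]
Global weak solutions were constructed in \cite{GNS}. The Cauchy problem is globally well posed for regular data \cite{NW} and in $H^1\times H^1\times L^2$ \cite{BT}.

The potentials created by the particle decay only like $t^{-1}$ along its trajectory, so that the asymptotic form of $u$ must contain a divergent phase. The basic problem of scattering theory is to construct a solution with a prescribed asymptotic state $(u_+,A_+,\dot A_+)$. Two methods have been used for it.

The first one, which originates in \cite{O}, is a contraction argument around an explicit approximate solution. It was applied to (MS)$_3$ for small data by Tsutsumi \cite{T} and Shimomura \cite{S}, and for large Maxwell data by Ginibre and Velo \cite{GV2}. In \cite{GV2}, $u_+$ has three moments in $H^1$ and one in $H^3$, two norms of its Fourier transform $w_+$ are small, and several derivatives of the Maxwell data are integrable.

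The second method splits $u$ into an amplitude and a phase. It removes the smallness condition, for vanishing Maxwell data in \cite{GV1} and for general ones in \cite{GV3}. See \cite{GV4} for uniqueness and \cite{LW} for the Lorenz gauge. In \cite{GV3}, $w_+$ belongs to $H^5$ and vanishes near the unit sphere, and the Maxwell data are regular and decaying. Both methods need an approximate solution whose error decays at a definite rate, and therefore stay far from the space defined by the conservation laws.

Here we solve the problem in that space for all \emph{subluminal} states, namely those for which $w_+$ vanishes almost everywhere outside the unit ball $B$. The variable of $w_+$ is the asymptotic velocity, so this means that the particle does not travel faster than light. The data may be arbitrarily large, $w_+$ is an arbitrary element of $L^2(B)$, and the Maxwell data only have finite energy.

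We now describe the asymptotic form and the method. Let $\omega=(-\Delta)^{1/2}$ and
\[
A_0(t)=\cos\omega t\ A_++\omega^{-1}\sin\omega t\ \dot A_+,\qquad
(MDf)(x)=(it)^{-3/2}e^{ix^2/2t}f(x/t).
\]
For a real phase $\psi(t,v)$, $v\in B$, we put
\begin{equation}\label{ua}
u_a=MD\,e^{-i\psi(t)}w_+ ,
\end{equation}
and we look for solutions such that
\begin{equation}\label{conv}
\|u-u_a\|_2+\|\nabla u-i(x/t)u_a\|_2+\|\partial(A-A_0)\|_2\longrightarrow0\qquad(t\to+\infty).
\end{equation}
This is convergence in the energy norm, with $i(x/t)u_a$ in place of $\nabla u_a$, which need not be a function. Every solution carries a natural phase, the integral of its potentials along the rays $x=tv$:
\begin{equation}\label{phi}
\varphi(t,v)=\int_1^t(V-v\cdot A)(s,sv)\,ds .
\end{equation}
Phases computed from the solution itself were used for other long range equations in \cite{HN}. The construction has two steps.

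\medskip\noindent\underline{Step 1.} We show that $MDe^{-i\varphi}f$, for smooth $f$ supported in $B$ and after a small correction of the phase, is an approximate solution of the linear Schr\"odinger equation in the \emph{exact} potentials. The error is controlled by the charge and the energy only, so that no bootstrap assumption is needed. This uses a decay estimate for the exchange of energy with smooth free waves (Section 2) and the absence of resonance between such waves and subluminal rays (Section 3).

\medskip\noindent\underline{Step 2.} We impose the asymptotic form at a finite time $n$, adjust the phase by the Schauder theorem and let $n\to\infty$. The conservation laws turn weak convergence into (\ref{conv}). For short range nonlinear Schr\"odinger equations, this use of compactness is due to Nakanishi \cite{N}. It is carried out in Section 4, and the phase is made explicit in Section 5.

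\medskip
Some notation is needed for the statements. The Fourier transform $F$ is unitary, $\|\cdot\|_p$ is the norm of $L^p(\R^3)$, $p'$ is the conjugate exponent and $\langle x\rangle=(1+x^2)^{1/2}$. With $\dot H^1\subset L^6$, the energy space is
\[
\E=\{(u,A,\dot A)\in H^1\times\dot H^1\times L^2:\ A,\dot A\ \hbox{real and divergence free}\}.
\]
A \emph{finite energy solution} is a distributional solution of (\ref{MS}) in $\R^{3+1}$ such that $(u,A,\partial_tA)$ is a bounded and weakly continuous function of time with values in $\E$. We put $w_+=Fu_+$ and $E_+=\frac12(\|\nabla u_+\|_2^2+\|\nabla A_+\|_2^2+\|\dot A_+\|_2^2)$.

\head{Proposition 1.1.}{\it Let $(u_+,A_+,\dot A_+)\in\E$ be subluminal. Then there exists a finite energy solution $(u,A)$ which satisfies (\ref{conv}) with $\psi=\varphi$. Furthermore $\|u(t)\|_2=\|u_+\|_2$ and $E(t)\le E_+$ for all $t$, and $E(t)\to E_+$ as $t\to+\infty$.}

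\head{Proposition 1.2.}{\it Assume in addition that $\langle x\rangle^\sigma u_+\in L^2$ for some $\sigma>0$. Then there exists a finite energy solution with the same properties, but with the explicit phase
\begin{equation}\label{expl}
\psi=\varphi_0+(\ln t)\big(g(|w_+|^2)-v\cdot\widetilde A_1\big),\qquad \varphi_0(t,v)=-\int_1^tv\cdot A_0(s,sv)\,ds,
\end{equation}
where
\[
\widetilde A_1=\int_1^\infty \nu^{-3}\,\omega^{-1}\sin(\omega(\nu-1))\,\big[(Px|w_+|^2)(\cdot/\nu)\big]\,d\nu
\]
converges in $L^1(B)$. If moreover $\omega^{-\sigma}(\nabla A_+,\dot A_+)\in L^2$, then $\|u-u_a\|_2$ is bounded by a negative power of $t$.}

\head{Remark 1.1.} In Proposition 1.1, $w_+$ is the limit of $e^{i\varphi}(MD)^{-1}u$ and $\varphi$ is fixed by the solution. The solution therefore determines its asymptotic state, including the argument of $w_+$, and the proposition says that every subluminal state of $\E$ occurs.

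\head{Remark 1.2.} The logarithmic term in (\ref{expl}) is the phase of \cite{GV2}. The term $\varphi_0$ accounts for the slow decay of a general wave of finite energy. If $x\cdot A_0$ and $\nabla(x\cdot A_0)$ are $O(t^{-1})$ in $L^\infty$, as in \cite{GV2}, then $\varphi_0(t)$ converges in $C^{1/2}$ to a limit $\varphi_0(\infty)$. Applying Proposition 1.2 to $e^{i\varphi_0(\infty)}w_+$, with a smaller $\sigma$, then removes $\varphi_0$ from (\ref{expl}).

\head{Remark 1.3.} One would like to have Proposition 1.1 on the whole of $\E$. We can neither prove nor disprove that statement. The operator $L_v$ of Section 3 is no longer elliptic for $|v|>1$, where the particle resonates with free electromagnetic waves. In that respect our results do not contain those of \cite{GV2,GV3}, which allow such velocities. Moreover our solutions are weak limits of regular ones, and we do not prove that they are unique or that $E(t)$ is constant. The result of \cite{BT} does not apply to them directly, since $A(t)$ need not belong to $L^2$.

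\section{Preliminary estimates of the Maxwell field}

A solution is called \emph{regular} if $(u,A,\partial_tA)\in C(\R,H^2\times H^2\times H^1)$. We use the following facts (\cite{NW} and Theorem 1 of \cite{BT}, up to a rescaling). Data in $\E\cap(H^2\times H^2\times H^1)$, given at any time, generate a unique regular solution. It conserves $\|u\|_2$ and $E$. It depends continuously on the data for the norm of $H^1\times H^1\times L^2$, uniformly on bounded time intervals.

In this section, in the next one and in Proposition 4.1, $(u,A)$ is a regular solution with $\|u\|_2^2+E\le E_1$, and $C$ denotes constants depending only on $E_1$. The diamagnetic, Sobolev and H\"older inequalities give
\begin{equation}\label{en}
\|u\|_{H^1}+\|\nabla_Au\|_2+\|\partial A\|_2+\|\nabla V\|_2+\|A\|_6+\|V\|_6+\|J\|_1+\|J\|_{3/2}\le C .
\end{equation}
The functions $X_\pm=e^{\pm it\omega}(\partial_t\mp i\omega)A$ satisfy $\|X_\pm\|_2=\|\partial A\|_2$ and $\partial_tX_\pm=e^{\pm it\omega}PJ$. Hence for every bounded interval $I$
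\begin{equation}\label{rad}
\Big\|\int_Ie^{\pm is\omega}PJ(s)\,ds\Big\|_2\le C .
\end{equation}

A smooth free wave decays like $t^{-1}$ in $L^\infty$, so that its pairing with $J\in L^1$ just fails to be integrable. The next result gains a power of $t$.

\head{Proposition 2.1.}{\it There is an absolute constant $N_0$ with the following property. Let $\Lambda\ge2$ and let $\gamma$ be a vector field such that $F\gamma$ is smooth and supported in $\Lambda^{-1}\le|\xi|\le\Lambda$. Then for $1\le t\le t'$}
\begin{equation}\label{pair}
\Big|\int_t^{t'}\langle e^{\mp is\omega}\gamma,PJ(s)\rangle\,ds\Big|\le C\Lambda^{N_0}\|F\gamma\|_{C^8}\ t^{-1/240}.
\end{equation}

\head{Proof.} Let $C_\gamma$ stand for $C\|F\gamma\|_{C^8}$ times a fixed power of $\Lambda$. By complex conjugation we may take the upper sign. Replacing $\gamma$ by $P\gamma$, we may assume $\nabla\cdot\gamma=0$ and replace $PJ$ by $J$. It suffices to bound the integral over an interval $I\subset[T,2T]$ by $C_\gamma T^{-1/240}$, and by (\ref{rad}) we may take $T$ large. We put $R=T^{1/2}$ and $\mu=T^{-1/5}$.

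Let $\nu$ run over a maximal $R^{-1}$-separated subset of the unit sphere. Let $\pi_\nu(\xi)$ be the usual partition of unity, homogeneous of degree zero and supported within an angle $O(R^{-1})$ of $\nu$ \cite{SSS}. Define
\[
G_\nu(s)=e^{-is\omega}\pi_\nu(-i\nabla)\gamma,\qquad \zeta_\nu(s,x)=\langle(x-s\nu)/R\rangle^{-3}.
\]
In the variables $\xi_1=\xi\cdot\nu$ and $\xi'=R(\xi-\xi_1\nu)$, the function $s(|\xi|-\xi_1)=sR^{-2}|\xi'|^2/(|\xi|+\xi_1)$ and the symbol $\pi_\nu$ have derivatives bounded by powers of $\Lambda$ on the support of $\pi_\nu F\gamma$, for $s\le2T$. Integration by parts in those variables gives
\begin{equation}\label{tube}
|G_\nu(s,x)|\le C_\gamma T^{-1}\langle x\cdot\nu-s\rangle^{-1}\zeta_\nu(s,x)^2,\qquad T\le s\le2T .
\end{equation}
The points $s\nu$ are $R$-separated and lie on a sphere, so that $\sum_\nu\zeta_\nu\le C$. The first and second derivatives of $\zeta_\nu$ are bounded by $CR^{-1}\zeta_\nu$.

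Let $m_\nu(s)=\int\zeta_\nu\rho\,dx$. We call $\nu$ heavy if $m_\nu(s)>\mu$ for some $s\in[T,2T]$, and light otherwise.

\smallskip\noindent\underline{Heavy directions.} Since $\partial_t\rho+\nabla\cdot J=0$, we have $|m_\nu'|\le CR^{-1}$. A heavy $\nu$ therefore satisfies $\int_T^{2T}m_\nu\,ds\ge C^{-1}\mu^2R$. As $\sum_\nu m_\nu\le C$, there are at most $CR\mu^{-2}$ heavy directions. Their caps cover a solid angle at most $CR^{-1}\mu^{-2}$, so that
\[
\Big\|\sum_{\rm heavy}\pi_\nu(-i\nabla)\gamma\Big\|_2\le C_\gamma R^{-1/2}\mu^{-1}=C_\gamma T^{-1/20}.
\]
By (\ref{rad}), their contribution to the integral obeys the same bound.

\smallskip\noindent\underline{Light directions.} From now on all sums are over light $\nu$. Put $u_\nu=\zeta_\nu u$, and let $\|f\|_{Y_\nu}$ be the supremum of the $L^2$ norms of $f$ on the planes orthogonal to $\nu$. By (\ref{tube}) and the Schwarz inequality,
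\begin{equation}\label{light}
\sum\int_I\!\int|J||G_\nu|\le \frac{C_\gamma}T\sum\int_T^{2T}\|u_\nu\|_{Y_\nu}\|\zeta_\nu\nabla_Au\|_2\,ds
\le C_\gamma\Big(\frac1T\int_T^{2T}\sum\|u_\nu\|_{Y_\nu}^2ds\Big)^{1/2}.
\end{equation}
The equation for $u$ reads $(i\partial_t+\frac12\Delta)u=i\nabla\cdot(Au)+(\frac12A^2+V)u$. Since $L^{3/2}\subset H^{-1}$, the function $f_\nu=(i\partial_t+\frac12\Delta)u_\nu$ satisfies
\[
\|f_\nu\|_{H^{-1}}\le C\|(|A|+V)u_\nu\|_2+CR^{-1}\|u_\nu\|_2 .
\]
For light $\nu$, interpolation between $L^2$ and $L^6$ gives $\|\zeta_\nu^{1/2}u\|_3^3\le C\mu^{1/2}\|\zeta_\nu^{1/2}u\|_{H^1}^2$. Therefore
\[
\sum\|(|A|+V)u_\nu\|_2^2\le\Big(\sum\|\zeta_\nu^{1/2}(|A|+V)\|_6^6\Big)^{1/3}\Big(\sum\|\zeta_\nu^{1/2}u\|_3^3\Big)^{2/3}\le C\mu^{1/3},
\]
and $\sum\|f_\nu\|_{H^{-1}}^2\le C\mu^{1/3}$.

We cut $[T,2T]$ into intervals $[s_0,s_0+\beta]$ with $\beta$ comparable to $\mu^{-1/12}$. On each of them we write $u_\nu=u_\nu'+u_\nu''$, where $u_\nu'=e^{i(s-s_0)\Delta/2}u_\nu(s_0)$. The Plancherel theorem in the variables orthogonal to $\nu$ and the one dimensional Strichartz estimate $\|e^{is\partial_z^2/2}f\|_{L^4_sL^\infty_z}\le C\|f\|_{L^2(\R)}$ (see \cite{KT}) yield
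\[
\beta^{-1}\int_{s_0}^{s_0+\beta}\sum\|u_\nu'\|_{Y_\nu}^2ds\le C\beta^{-1/2}\le C\mu^{1/24}.
\]
On the other hand $\sum\|u_\nu''\|_{H^1}^2\le C$, and $\sum\|u_\nu''\|_{H^{-1}}^2\le C\beta^2\mu^{1/3}$ by the Duhamel formula. Since $\|f\|_{Y_\nu}^2\le2\|f\|_2\|\nabla f\|_2\le C\|f\|_{H^{-1}}^{1/2}\|f\|_{H^1}^{3/2}$, we obtain
\[
\sum\|u_\nu''\|_{Y_\nu}^2\le C(\beta^2\mu^{1/3})^{1/4}\le C\mu^{1/24}.
\]
Thus (\ref{light}) is at most $C_\gamma\mu^{1/48}=C_\gamma T^{-1/240}$. \eop

We now fix a time $\tau\ge1$ and denote by $A^0$ the free wave with the same Cauchy data as $A$ at time $\tau$. Then
\begin{equation}\label{adv}
A'(t)\equiv A(t)-A^0(t)=\int_t^\tau\omega^{-1}\sin(\omega(s-t))PJ(s)\,ds .
\end{equation}
No constant below depends on $\tau$. The letter $\lambda$ runs over $1,\frac12,\frac14,\dots$. We denote by $S_\lambda$ smooth radial Littlewood-Paley multipliers supported in $\lambda/2\le|\xi|\le2\lambda$, such that $S_>=1-\sum_\lambda S_\lambda$ is supported in $|\xi|\ge1$. We write
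\[
r=t+\lambda^{-1},\qquad \kappa=\lambda r=1+\lambda t,\qquad \|f\|_{(r)}=\|\langle x/r\rangle^{-2}f\|_2 .
\]

\head{Lemma 2.1.}{\it For $1\le t\le\tau$,}
\begin{equation}\label{self}
\|S_\lambda(\partial A',\nabla V)(t)\|_{(r)}\le C\min(1,\lambda^{1/2}\kappa\ln r).
\end{equation}

\head{Proof.} The bound by $C$ follows from (\ref{en}), and $\|S_\lambda\nabla V\|_2\le C\lambda^{1/2}\|\rho\|_1$. The components of $S_\lambda\partial A'$ are combinations of integrals $\int_t^\tau k(s-t)*J(s)\,ds$. Here $k(s)$ is the kernel of $e^{\pm is\omega}S_\lambda P$, possibly composed with a Riesz transform. The standard stationary phase estimate is
\[
|k(s,x)|\le C\lambda^3\langle\lambda s\rangle^{-1}\langle\lambda(|x|-s)\rangle^{-2},\qquad s\ge0,
\]
and the integral of $\langle x/r\rangle^{-4}$ over any sphere is at most $Cr^2$. Together with the Plancherel theorem, this gives
\[
\sup_y\|k(s,\cdot-y)\|_{(r)}\le C\lambda^{3/2}\min(1,r/s).
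\]
Since $\|J\|_1\le C$, the times $s\le r^{n_0}$ contribute at most $Cn_0\lambda^{3/2}r\ln r$, as required, for any fixed $n_0\ge1$.

Consider the integral over $r^{n_0}\le s\le\tau$. By (\ref{rad}) it is bounded in $L^2$, so that the region $|x|\ge r^4$ contributes at most $Cr^{-6}$ to its weighted norm. Its value at a point with $|x|\le r^4$ has the form (\ref{pair}), with $\Lambda=2r$ and $\|F\gamma\|_{C^8}\le Cr^{32}$. That value is at most $Cr^{-2}$ if $n_0=240(N_0+34)$. The weighted norm is therefore at most $Cr^{-1/2}\le C\lambda^{3/2}r$. \eop

\section{Estimates of the phase}

In this section we decompose $\varphi$ into a regular part and a convergent part. We define
\[
a(t,v)=tA(t,tv),\qquad W(t,v)=(V-v\cdot A)(t,tv)=\partial_t\varphi .
\]
The superscripts $0$ and $'$ on $a$, $W$ and $\varphi$ denote the contributions of $A^0$ and of $(V,A')$. The subscripts $\lambda$ and $>$ mean that $S_\lambda$ or $S_>$ is applied to the potentials before the substitution $x=tv$.

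For $0<d\le1/2$ we put $B_d=\{|v|<1-d\}$ and we denote by $\|\cdot\|_{k,d}$ the norm of $H^k(B_d)$. The symbol $C_d$ stands for $C$ times a fixed power of $1/d$, and $\ell=1+\ln t$.

From (\ref{en}), by a change of variables and interpolation,
\begin{gather}
\|a\|_{H^1(B)}+t\|W\|_{H^1(B)}+\|\varphi\|_{H^1(B)}\le Ct^{1/2},\label{H1}\\
\|W^0_>\|_{H^{1/4}(B)}+\|W'_>\|_{H^{1/4}(B)}\le Ct^{-5/4},\qquad \|a_>\|_{H^{3/4}(B)}\le Ct^{1/4}.\label{high}
\end{gather}

The subluminal condition enters through the identity
\[
\Box=(\partial_t+v\cdot\nabla)(\partial_t-v\cdot\nabla)+L_v,\qquad L_v=-\Delta+(v\cdot\nabla)^2 ,
\]
in which $v$ is a parameter. This is the computation behind the Li\'enard-Wiechert potentials. For $v\in B_d$ the symbol of $L_v$ is at least $d|\xi|^2$, and $\partial_t+v\cdot\nabla$ is the derivative along the ray $x=tv$. Applying $L_v^{-1}S_\lambda$ to $\Box A^0=0$ and to $\Box A'=PJ$, we find
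\begin{equation}\label{nf}
W^0_\lambda=\partial_t\Psi^0_\lambda,\qquad W'_\lambda=\partial_t\Psi'_\lambda+Q_\lambda ,
\end{equation}
where
\[
\Psi'_\lambda=\big[v\cdot L_v^{-1}(\partial_t-v\cdot\nabla)S_\lambda A'\big](t,tv),\qquad
Q_\lambda=\big[S_\lambda(V-v\cdot L_v^{-1}PJ)\big](t,tv),
\]
and $\Psi^0_\lambda$ is defined like $\Psi'_\lambda$ with $A^0$ in place of $A'$.

The numbers $c_\lambda=\|S_\lambda\partial A^0(t)\|_2$ do not depend on $t$, and $\sum c_\lambda^2\le C$. Hence
\begin{equation}\label{c}
c(t)\equiv\sum_\lambda\min\big(\lambda t,(\lambda t)^{-1}\big)^{1/8}c_\lambda
\quad\hbox{satisfies}\quad c(t)+\int_1^\infty c(s)^2\,\frac{ds}s\le C .
\end{equation}

\head{Lemma 3.1.}{\it For $1\le t\le\tau$ and $0\le k\le3$,}
\begin{align}
\|W^0_\lambda\|_{k,d}+t^{-1}\|a^0_\lambda\|_{k,d}+\lambda\|\Psi^0_\lambda\|_{k,d}&\le C_d\,\lambda^{1/2}\kappa^{k-3/2}c_\lambda,\label{t0}\\
\|W'_\lambda\|_{k,d}+t^{-1}\|a'_\lambda\|_{k,d}+\lambda\|\Psi'_\lambda\|_{k,d}&\le C_d\,\lambda^{1/2}\kappa^{k-3/2}\min(1,\lambda^{1/2}\kappa\ln r),\label{t1}\\
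\|Q_\lambda\|_{k,d}&\le C_d\,\lambda\,\kappa^{k-3/2}.\label{t2}
\end{align}

\head{Proof.} Each of the functions $W_\lambda$, $t^{-1}a_\lambda$, $\Psi_\lambda$, $Q_\lambda$ has the form $z(v)=[m(v,-i\nabla)S_\lambda f](tv)$. The symbol $m$ is smooth and homogeneous of degree $-j$ in $\xi$, and its derivatives are bounded by powers of $1/d$ for $v\in B_d$, $|\xi|=1$. For $W_\lambda$ and $a_\lambda$, $j=1$, and for $\Psi_\lambda$, $j=2$, with $f=\partial A^0$ or $f=(\partial A',\nabla V)$. For $Q_\lambda$, $j=2$ and $f=(\rho,J)$.

A derivative in $v$ either falls on $m$ or acts as $t\nabla_x$. Hence
\[
|\partial_v^\alpha z(v)|\le C_d\,\lambda^{-j}\kappa^{|\alpha|}\int\lambda^3\langle\lambda(tv-x)\rangle^{-6}|S_\lambda f(x)|\,dx .
\]
For $v\in B$ we have $\langle x/r\rangle\le C\langle\lambda(tv-x)\rangle$. The $L^2(B)$ norm of the integral is therefore at most $Ct^{-3/2}\|S_\lambda f\|_{(r)}$ by the Young inequality, and at most $C\lambda^{3/2}\|S_\lambda f\|_{(r)}$ by the Schwarz inequality. This gives
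\[
\|z\|_{k,d}\le C_d\,\lambda^{3/2-j}\kappa^{k-3/2}\|S_\lambda f\|_{(r)}
\]
for integer $k$, and for all $k$ by interpolation. It remains to use (\ref{self}) and $\|S_\lambda(\rho,J)\|_2\le C\lambda^{3/2}$. \eop

\head{Proposition 3.1.}{\it There is a decomposition $\varphi=\Phi+\theta$ into real functions on $[1,\tau]\times B$, with $\theta(1)=0$, such that, with $b=a+\nabla\Phi$,
\begin{align}
\|\Phi\|_{2,d}&\le C_d\,t^{1/2}\ell,\label{p1}\\
\|\partial_t\theta\|_{1/4,d}&\le C_d\big(t^{-17/16}+t^{-1}c(t)^2\big),\label{p2}\\
\|\partial_t\theta+|b|^2/2t^2\|_{0,d}&\le C_d\,t^{-33/32}.\label{p3}
\end{align}
Furthermore}
\begin{equation}\label{p4}
\|\varphi'\|_{1/4,d}\le C_d\,\ell^2 .
\end{equation}

\head{Proof.} \underline{The free field.} We have $\varphi^0_\lambda=\int_1^tW^0_\lambda ds=\Psi^0_\lambda(t)-\Psi^0_\lambda(1)$. We use the first expression if $\lambda t\le1$ and the second one otherwise. Then (\ref{t0}) gives, for $1/2\le k\le2$,
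\[
\|a^0_\lambda\|_{k,d}+\|\varphi^0_\lambda\|_{k+1,d}\le C_d\,t^{1/2}(\lambda t)^{1/2}\kappa^{k-3/2}c_\lambda .
\]
Put $b_\lambda=a^0_\lambda+\nabla\varphi^0_\lambda$ and $b_*=\sum_{\lambda\le t^{-7/8}}b_\lambda$. Summing over $\lambda$, we get
\begin{equation}\label{free}
\begin{aligned}
\|b_*\|_{7/8,d}&\le C_d\,t^{1/2}c(t),&\qquad \|b_*\|_{2,d}&\le C_d\,t^{5/8},\\
\sum_{\lambda>t^{-7/8}}\|b_\lambda\|_{3/4,d}&\le C_d\,t^{15/32},&\qquad \sum_\lambda\|\varphi^0_\lambda\|_{2,d}&\le C_d\,t^{1/2}\ell .
\end{aligned}
\end{equation}
Define $\chi(t)=\int_1^t|b_*(s)|^2(2s^2)^{-1}ds$. In dimension three, $H^2$ is an algebra and the product maps $H^{7/8}\times H^{7/8}$ into $H^{1/4}$. Hence
\begin{equation}\label{chi}
\|\chi\|_{2,d}\le C_d\,t^{1/4},\qquad \|\partial_t\chi\|_{1/4,d}\le C_d\,t^{-1}c(t)^2 .
\end{equation}

\noindent\underline{The field of the particle.} Define
\[
Q=\sum_{\lambda>t^{-3/4}}Q_\lambda,\qquad \Phi'=\sum_\lambda\varphi'_\lambda-\int_1^tQ\,ds .
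\]
By (\ref{t2}),
\begin{equation}\label{Q}
\|Q\|_{1/4,d}\le C_d\,t^{-17/16}.
\end{equation}
The frequencies $\lambda\le1/t$ do not occur in $Q(s)$ for $s\le t$. By (\ref{t1}),
\[
\sum_{\lambda\le1/t}\big(\|\varphi'_\lambda\|_{2,d}+\|a'_\lambda\|_{2,d}\big)\le C_d\sum_{\lambda\le1/t}\lambda t\ln(2/\lambda)\le C_d\,\ell .
\]
There are at most $C\ell$ other frequencies. By (\ref{nf}), each of them contributes to $\Phi'$ the term
\[
\Psi'_\lambda(t)-\Psi'_\lambda(1)+\int_1^t{\bf 1}(\lambda\le s^{-3/4})\,Q_\lambda(s)\,ds .
\]
By (\ref{t1}), $\|\Psi'_\lambda(1)\|_{2,d}\le C_d\ell$. In the integral $\lambda s\le t^{1/4}$, so that by (\ref{t2}) its norm in $H^2(B_d)$ is at most $C_dt^{3/8}$. Finally, by (\ref{t1}), both $\|\Psi'_\lambda(t)\|_{k,d}$ and (if $k\ge1$) $\|a'_\lambda(t)\|_{k-1,d}$ are bounded by
\[
C_d\min\big(t^{1/2}\kappa^{k-2},\ \kappa^{k-1/2}\ell\big).
\]
That minimum is at most $t^{1/2}$ for $k=2$ and at most $\ell$ for $k=1/4$. For $k=7/4$ it is at most $t^{5/12}\ell$, by the geometric mean with weights $5/6$ and $1/6$. Therefore
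\begin{equation}\label{prime}
\|\Phi'\|_{2,d}\le C_d\,t^{1/2}\ell,\qquad \|\Phi'\|_{7/4,d}+\sum_\lambda\|a'_\lambda\|_{3/4,d}\le C_d\,t^{5/12}\ell^2 .
\end{equation}
The case $k=1/4$, together with $\int_1^\tau\|Q_\lambda\|_{1/4,d}\,ds\le C_d$ and (\ref{high}), proves (\ref{p4}).

\smallskip\noindent\underline{The decomposition.} We take
\[
\Phi=\sum_\lambda\varphi^0_\lambda+\Phi'+\chi,\qquad \theta=\int_1^t(W_>+Q)\,ds-\chi .
\]
Then (\ref{p1}) and (\ref{p2}) follow from (\ref{high}) and (\ref{free})--(\ref{prime}). The same estimates show that
\[
b-b_*=a_>+\sum_\lambda a'_\lambda+\nabla\Phi'+\nabla\chi+\sum_{\lambda>t^{-7/8}}b_\lambda
\]
has norm at most $C_dt^{15/32}$ in $H^{3/4}(B_d)\subset L^4(B_d)$. Thus $\||b|^2-|b_*|^2\|_{0,d}\le C_dt^{31/32}$. Since
\[
\partial_t\theta+|b|^2/2t^2=W_>+Q+(|b|^2-|b_*|^2)/2t^2,
\]
this proves (\ref{p3}). \eop

\section{The Cauchy problem at infinite initial time}

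We write $u=MDw$. Since $\nabla_AMD=MD(iv+t^{-1}\nabla_a)$, the Schr\"odinger equation becomes
\begin{equation}\label{w}
\big(i\partial_t+(2t^2)^{-1}\Delta_a-W\big)w=0,\qquad \nabla\cdot a=0 .
\end{equation}
We fix an even nonnegative function $j\in C_0^\infty(B)$ of integral one and put $j_\delta=\delta^{-3}j(\cdot/\delta)$.

Let $Z=H^{1/4}\cap L^\infty$. If $y_1\in Z$ vanishes outside $B_d$ and $\vartheta$ is real, then
\begin{equation}\label{Z}
\|e^{i\vartheta}y_1\|_Z\le C\|y_1\|_Z\big(1+\|\vartheta\|_{1/4,d}\big).
\end{equation}
To see this, extend $\vartheta$ from $B_d$ to $\R^3$ and express the $H^{1/4}$ norm by differences. For $y\in L^2$ vanishing outside $B$ we define
\[
\K(y,\varepsilon)=\inf\big\{\|y-y_1\|_2+\varepsilon\,d^{-N_1}\|y_1\|_Z\big\}.
\]
The infimum is over $0<d\le1/2$ and over $y_1\in Z$ vanishing outside $B_d$. The absolute constant $N_1$ is taken larger than all the powers of $1/d$ which occur in the next proof. The function $\K(y,\varepsilon)$ is nondecreasing in $\varepsilon$, is bounded by $\|y\|_2$ and tends to zero with $\varepsilon$. Finally we put $\eta_1=1/288$ and
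\[
h(t)=t^{-\eta_1}+\int_t^\infty c(s)^2\,\frac{ds}s .
\]

The next result completes Step 1. Its second part is needed only in Section 5.

\head{Proposition 4.1.}{\it Let $y\in L^2$ vanish outside $B$, with $\|y\|_2^2\le E_1$, and assume that
\begin{equation}\label{final}
w(\tau)=j_{\tau^{-3/4}}*\big(e^{-i\varphi(\tau)}y\big).
\end{equation}
Let $1\le t\le\tau$.

(1) We have $\|w(t)-e^{-i\varphi(t)}y\|_2\le C\K(y,h(t))$.

(2) Let $\rho_1=t^{-3}|y(x/t)|^2$ and $J_1=(x/t)\rho_1$. There is a vector field $\widetilde J$ with $P\widetilde J=PJ(t)$, $\|\widetilde J\|_{3/2}\le C$ and}
\[
\|\rho(t)-\rho_1\|_1+\|\widetilde J-J_1\|_1\le C\K(y,t^{-\eta_1}).
\]

\head{Proof.} Fix $t$, choose $d$ and $y_1$ as in the definition of $\K$, and put
\[
\varepsilon_1=\|y-y_1\|_2+t^{-\eta_1}d^{-N_1}\|y_1\|_Z .
\]
By (\ref{p2}) and (\ref{c}), $\|\theta(\tau)\|_{1/4,d}\le C_d$. Let $\delta=(d/4)t^{-1/72}$ and $f=j_\delta*(e^{-i\theta(\tau)}y_1)$. Then $f\in C_0^\infty(B_{d/2})$, and by (\ref{Z})
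\begin{equation}\label{f}
\|f-e^{-i\theta(\tau)}y\|_2\le C\varepsilon_1,\qquad \|f\|_\infty\le\|y_1\|_Z,\qquad \|f\|_{C^2}\le C_d\,t^{1/36}\|y_1\|_Z .
\end{equation}
We compare $w(s)$ with $\phi(s)=e^{-i\Phi(s)}f$ for $t\le s\le\tau$. The function $\phi(s)$ is compactly supported and belongs to $H^2$. The operator in (\ref{w}) maps it to
\[
e^{-i\Phi}\Big\{-\big(\partial_s\theta+|b|^2/2s^2\big)f+(2s^2)^{-1}\big(\Delta f-2ib\cdot\nabla f-i(\Delta\Phi)f\big)\Big\}.
\]
By (\ref{H1}), (\ref{p1}) and (\ref{p3}), the $L^2$ norm of this error is at most $C_d\|f\|_{C^2}s^{-33/32}$. Its integral over $s\ge t$ is at most $C\varepsilon_1$, since $1/32-1/36=\eta_1$. Moreover
\begin{equation}\label{grad}
\|\nabla\phi(s)\|_2\le C_d\|f\|_{C^1}s^{1/2}(1+\ln s),
\end{equation}
so that $\|j_{\tau^{-3/4}}*\phi(\tau)-\phi(\tau)\|_2\le C\varepsilon_1$. With (\ref{final}) and (\ref{f}) this gives $\|w(\tau)-\phi(\tau)\|_2\le C\varepsilon_1$. As $-\frac12\Delta_A+V$ is symmetric on $H^2$, the $L^2$ estimate for $MD(w-\phi)$ yields
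\begin{equation}\label{cook}
\|w(t)-\phi(t)\|_2\le C\varepsilon_1 .
\end{equation}

\noindent\underline{Part (1).} By (\ref{f}) and (\ref{p2}),
\begin{align*}
\|\phi(t)-e^{-i\varphi(t)}y\|_2=\|f-e^{-i\theta(t)}y\|_2&\le C\varepsilon_1+\|y_1\|_\infty\|\theta(\tau)-\theta(t)\|_{0,d}\\
&\le C\varepsilon_1+C_d\|y_1\|_Z\,h(t).
\end{align*}
We add (\ref{cook}) and take the infimum over $d$ and $y_1$.

\smallskip\noindent\underline{Part (2).} If $y=0$ or $\K(y,t^{-\eta_1})\ge1/2$, we take $\widetilde J=J(t)$. Otherwise we arrange that $\varepsilon_1\le2\K(y,t^{-\eta_1})\le1$. Put $u_1=MD\phi(t)$ and $u_2=u(t)-u_1$. By (\ref{f})--(\ref{cook}), $\|u_1\|_{H^1}\le C$ and
\[
\|u_2\|_2+\|u_1\|_3+\|\nabla u_1-i(x/t)u_1\|_2+\big\||u_1|^2-\rho_1\big\|_1\le C\varepsilon_1 .
\]
This gives the estimate of $\rho-\rho_1$. We take
\[
\widetilde J=J-\nabla\im(\bar u_1u_2)=\im\bar u_1\nabla u_1+\im\bar u_2\nabla(u+u_1)-A\rho ,
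\]
which is bounded in $L^{3/2}$. The first term on the right is within $C\varepsilon_1$ of $J_1$ in $L^1$. The second one has $L^1$ norm at most $C\varepsilon_1$, and so does the third one, because
$\|A\rho\|_1\le\|Au\|_2\|u_2\|_2+\|u\|_2\|A\|_6\|u_1\|_3$. \eop

We turn to Step 2. From now on a subluminal state $(u_+,A_+,\dot A_+)\in\E$ is fixed, and constants may depend on it. Let $A_{0,n}$ be obtained from $A_0$ by restricting its Fourier transform to $1/n\le|\xi|\le n$. Given an integer $n\ge2$ and a real measurable function $\vartheta$ on $B$, we consider the regular solution with the following data at time $\tau=n$:
\begin{equation}\label{data}
w(n)=j_{n^{-3/4}}*(e^{-i\vartheta}w_+),\qquad (A,\partial_tA)(n)=(A_{0,n},\partial_tA_{0,n})(n).
\end{equation}
These data satisfy
\[
\|u(n)\|_2\le\|u_+\|_2,\qquad \|\nabla u(n)\|_2\le\|vw_+\|_2+Cn^{-1/4},\qquad \|u(n)\|_3\le Cn^{-1/8}.
\]
Furthermore, in general,
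\begin{equation}\label{L3}
\|Au\|_2+\|\nabla V\|_2\le C(\|\nabla A\|_2+\|u\|_2)\|u\|_3 .
\end{equation}
Hence $E\le E_++o(1)$ as $n\to\infty$, uniformly in $\vartheta$, and $E_1$ can be chosen independently of $n$ and $\vartheta$. Here $A^0=A_{0,n}$, so that $h\le h_0$, where $h_0$ is defined like $h$ with $A_0$ in place of $A^0$. By (\ref{c}), $h_0(t)\to0$ as $t\to\infty$.

\head{Lemma 4.1.}{\it Let $(u_n,A_n)$ be the solutions defined by (\ref{data}) for an arbitrary sequence $\vartheta_n$, and let $\varphi_n$ be their phases.

(1) A subsequence converges, weakly in $\E$ at each time, to a finite energy solution $(u,A)$ with $E(t)\le E_+$. Moreover $\varphi_n(t)\to\varphi(t)$ in $L^2(B)$ for each $t\ge1$.

(2) Assume that $\|w(t)-e^{-i\varphi(t)}y\|_2\to0$ as $t\to\infty$ for some $y$ with $|y|=|w_+|$. Then (\ref{conv}) holds with $u_a=MDe^{-i\varphi}y$. Furthermore $\|u(t)\|_2=\|u_+\|_2$ and $E(t)\to E_+$.}

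\head{Proof.} \underline{Part (1).} The bounds (\ref{en}) are uniform in $n$ and $t$. By the equations, $\partial_tu_n$ and $\partial_t^2A_n$ are bounded in $H^{-1}$. The Ascoli theorem provides a subsequence which converges weakly in $\E$ at each time, to a bounded and weakly continuous limit.

At each time $u_n$ and $A_n$ then converge in $L^p_{\rm loc}$ for $p<6$. It follows that $\rho_n\rightharpoonup\rho$ in $L^{6/5}$, so that $V_n\to V$ weakly in $\dot H^1$ and strongly in $L^p_{\rm loc}$. Likewise $\nabla_{A_n}u_n\rightharpoonup\nabla_Au$ in $L^2$ and $J_n\rightharpoonup J$ in $L^{3/2}$. By dominated convergence in time we can pass to the limit in (\ref{MS}) and in (\ref{phi}). The energy inequality follows by weak lower semicontinuity.

\smallskip\noindent\underline{Part (2).} Since $u\in L^\infty(H^1)$ and $\partial_tu\in L^\infty(H^{-1})$, the equation implies that $\|u(t)\|_2$ is constant. It is therefore equal to $\|y\|_2=\|u_+\|_2$.

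Let $X_{0,+}=(\dot A_+-i\omega A_+)$ be the constant value of $X_+$ for the wave $A_0$. We apply Proposition 2.1 to $(u_n,A_n)$ with $t'=n$ and let $n\to\infty$. This gives $|\langle\gamma,X_+(t)-X_{0,+}\rangle|\le C_\gamma t^{-1/240}$ for a dense set of $\gamma$. Thus $X_+(t)\rightharpoonup X_{0,+}$ in $L^2$, and
\begin{equation}\label{wk1}
\langle\partial A,\partial A_0\rangle\to\|\nabla A_+\|_2^2+\|\dot A_+\|_2^2 .
\end{equation}

Let now $f\in C_0^1(B)$ and $u_1=MDe^{-i\varphi}f$. Then $\|u-u_1\|_2\to\|y-f\|_2$, while $\|u_1\|_3+\|u_1\|_6\to0$. Interpolating between $L^2$ and $L^6$ and letting $f$ tend to $y$, we obtain $\|u(t)\|_3\to0$. By (\ref{L3}),
\begin{equation}\label{wk2}
\|\nabla u\|_2^2+\|\partial A\|_2^2=2E(t)+o(1).
\end{equation}
The bound (\ref{H1}) holds for the limit as well. An integration by parts therefore gives
\[
\langle\nabla u,i(x/t)u_1\rangle=\langle w,v^2e^{-i\varphi}f\rangle+O(t^{-1/2})\to\langle y,v^2f\rangle .
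\]
Letting $f$ tend to $y$ again, we find $\langle\nabla u,i(x/t)u_a\rangle\to\|vw_+\|_2^2=\|\nabla u_+\|_2^2$. With (\ref{wk1}) and (\ref{wk2}), this yields
\[
\|\nabla u-i(x/t)u_a\|_2^2+\|\partial(A-A_0)\|_2^2=2\big(E(t)-E_+\big)+o(1).
\]
Since $E(t)\le E_+$, both sides tend to zero. \eop

\head{Proof of Proposition 1.1.} Fix $n$ and consider the map which sends a real $\vartheta\in L^2(B)$ to the phase $\varphi(n)$ of the solution defined by (\ref{data}).

That map is continuous in $L^2(B)$. Indeed $e^{-i\vartheta}w_+$ depends continuously on $\vartheta$ in $L^2$ by dominated convergence, and hence so does $u(n)$ in $H^1$. By the continuous dependence recalled in Section 2, so do $V$ and $A$ in $C([1,n],L^6)$.

By (\ref{H1}), the range of the map lies in a closed ball of $H^1(B)$, which is a convex compact subset of $L^2(B)$. The Schauder theorem gives a fixed point $\vartheta_n$. The corresponding solution satisfies (\ref{final}) with $y=w_+$, so that by Proposition 4.1
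\[
\|w_n(t)-e^{-i\varphi_n(t)}w_+\|_2\le C\K(w_+,h_0(t)),\qquad 1\le t\le n .
\]
By Lemma 4.1, part (1), the same inequality holds for the limit, for all $t\ge1$. Its right hand side tends to zero as $t\to\infty$, and Lemma 4.1, part (2), completes the proof. \eop

\section{The explicit phase and completion of the proof}

In this section we prove Proposition 1.2. We first estimate the potentials in $L^1$ in terms of their sources.

\head{Lemma 5.1.}{\it For $1\le t\le s$ and $1<p<\infty$,}
\begin{gather*}
t\,\|g(f)(t\,\cdot)\|_{L^1(B)}\le C\|f\|_1,\\
t\,\big\|\big[\omega^{-1}\sin(\omega(s-t))f\big](t\,\cdot)\big\|_{L^1(B)}\le Cs^{-1}(s^2t)^{1/p'}\|f\|_p .
\end{gather*}

\head{Proof.} The left hand sides are $t^{-2}$ times $L^1$ norms over $|x|<t$. The first estimate is then immediate. For the second one, put $s'=s-t$ and use the Kirchhoff formula. The sphere of centre $x'$ and radius $s'$ meets the ball $|x|<t$ in an area at most $C\min(s',t)^2$, and only if $||x'|-s'|<t$. That shell has volume at most $Cs^2t$, and $\min(s',t)^2/s'\le2t^2/s$. We conclude by the H\"older inequality. \eop

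By assumption $w_+\in H^\sigma$, so that $w_+\in L^{2q_0}$ for some $q_0\in(1,3/2]$. We fix $q\in(1,q_0)$. For $0<d\le1/4$, the function $w_d=j_d*({\bf 1}_{B_{2d}}w_+)$ vanishes outside $B_d$. Its distance to $w_+$ in $L^2$ is bounded by a power of $d$, and it is bounded in $L^{2q_0}$. Hence for some $\alpha\in(0,1)$ depending only on $\sigma$,
\begin{equation}\label{wd}
\|w_d\|_Z\le Cd^{-2},\qquad \|w_+-w_d\|_2+\big\||w_+|^2-|w_d|^2\big\|_q\le Cd^\alpha .
\end{equation}
Decreasing $\alpha$ if necessary, we also have by the H\"older inequality
\begin{equation}\label{hol}
\|(e^{i\vartheta}-e^{i\vartheta'})w_+\|_2\le C\|\vartheta-\vartheta'\|_{L^1(B)}^\alpha
\end{equation}
for all real $\vartheta$ and $\vartheta'$.

To a real function $m\in L^q$ vanishing outside $B$ we associate the sources $\rho[m]=t^{-3}m(x/t)$ and $J[m]=(x/t)\rho[m]$. For $1\le t\le\tau\le\infty$ we define a phase $\Gamma_\tau[m]$ by $\Gamma_\tau[m](1)=0$ and
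\[
\partial_t\Gamma_\tau[m](t,v)=\Big[g(\rho[m](t))-v\cdot\int_t^\tau\omega^{-1}\sin(\omega(s-t))PJ[m](s)\,ds\Big](tv).
\]
We have $\|J[m](s)\|_q\le s^{-3/q'}\|m\|_q$, and $P$ is bounded in $L^q$. By Lemma 5.1 the integral converges in $L^1(B)$ also for $\tau=\infty$, and $\Gamma_\tau[m](t)\to\Gamma_\infty[m](t)$ in $L^1(B)$ as $\tau\to\infty$. Furthermore
\begin{equation}\label{Gam}
\|\Gamma_\tau[m](t)\|_{L^1(B)}\le C\ell\,\|m\|_q,\qquad \|\Gamma_\tau[m](t)\|_{H^1(B)}\le C\ell\,\|m\|_2 .
\end{equation}
The second bound follows as in (\ref{H1}), because the gradients of both potentials have $L^2$ norm at most $Ct^{-1/2}\|m\|_2$. The substitution $s=t\nu$ shows that the phase (\ref{expl}) is $\psi=\varphi_0+\Gamma_\infty[|w_+|^2]$.

\head{Proof of Proposition 1.2.} Let $\psi_n=\varphi^0_n+\Gamma_n[|w_+|^2]$, where $\varphi^0_n$ is defined like $\varphi_0$ with $A_{0,n}$ in place of $A_0$. For each $t$, $\psi_n(t)\to\psi(t)$ in $L^1(B)$. We take $\vartheta=\psi_n(n)$ in (\ref{data}). Omitting the index $n$ on the solution and writing $\tau=n$, we define
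\[
\Theta=\varphi-\psi_n=\varphi'-\Gamma_\tau[|w_+|^2],\qquad y=e^{i\Theta(\tau)}w_+ .
\]
Then (\ref{final}) holds, but $y$ now depends on the solution. For some $\eta>0$ to be chosen below, we shall bound the finite quantity
\[
\N=\sup_{1\le t\le\tau}t^\eta\,\K(y,t^{-\eta_1})
\]
uniformly in $n$.

We first estimate $\Theta$. Since $|y|=|w_+|$, the sources $\rho_1$ and $J_1$ of Proposition 4.1 are $\rho[|w_+|^2]$ and $J[|w_+|^2]$. The difference $\widetilde J-J_1$ is bounded in $L^q$. Choose $p>1$ so close to $1$ that $p'\ge2q'$ and $3/p'\le\eta/4$. Proposition 4.1, part (2), and interpolation between $L^1$ and $L^q$ give
\[
\|(\rho-\rho_1)(s)\|_1+\|P(J-J_1)(s)\|_p\le C\K(y,s^{-\eta_1})^{1/2}\le C\N^{1/2}s^{-\eta/2}.
\]
By (\ref{adv}) and Lemma 5.1, $\|\partial_t\Theta\|_{L^1(B)}\le C\N^{1/2}t^{-1-\eta/4}$. Hence
\begin{equation}\label{Th}
\|\Theta(t')-\Theta(t)\|_{L^1(B)}\le C\N^{1/2}t^{-\eta/4},\qquad 1\le t\le t'\le\tau .
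\end{equation}

We next estimate $\K$. The point is that (\ref{p4}) and (\ref{Gam}) grow only logarithmically, so that we can afford to use the phase at a time much larger than $t$. We put
\[
t_1=\min(t^{4/\alpha},\tau),\qquad \Theta_1=\varphi'(t_1)-\Gamma_\tau[|w_d|^2](t_1),\qquad y_1=e^{i\Theta_1}w_d .
\]
By (\ref{Th}), (\ref{Gam}) and (\ref{wd}),
\[
\|\Theta(\tau)-\Theta_1\|_{L^1(B)}\le C\N^{1/2}t^{-\eta/\alpha}+C\ell\,d^\alpha ,
\]
the first term being absent if $t_1=\tau$. By (\ref{Z}), (\ref{p4}), (\ref{Gam}) and (\ref{wd}), we have $\|y_1\|_Z\le C\ell^2d^{-N_2}$ for an absolute constant $N_2$. Using (\ref{wd}) and (\ref{hol}) to estimate $y-y_1$, we obtain
\[
\K(y,t^{-\eta_1})\le C\big(\N^{\alpha/2}t^{-\eta}+\ell\,d^{\alpha^2}+\ell^2d^{-N_1-N_2}t^{-\eta_1}\big).
\]
We now choose
\[
\varepsilon=\frac{\eta_1}{2(N_1+N_2)},\qquad d=\frac{t^{-\varepsilon}}4,\qquad \eta=\frac12\min\Big(\varepsilon\alpha^2,\frac{\eta_1}2\Big).
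\]
This gives $\N\le C(1+\N^{\alpha/2})$, and therefore $\N\le C$.

Since $h(t)\ge\tau^{-\eta_1}$ for $t\le\tau$, it follows that $\K(y,h(t))\le Ch_0(t)^{\eta/\eta_1}$. Moreover
\[
e^{-i\varphi(t)}y=e^{-i\psi_n(t)}e^{i(\Theta(\tau)-\Theta(t))}w_+ .
\]
Restoring the index $n$, we deduce from Proposition 4.1, part (1), and from (\ref{hol}) and (\ref{Th}) that
\begin{equation}\label{last}
\|w_n(t)-e^{-i\psi_n(t)}w_+\|_2\le C\big(h_0(t)^{\eta/\eta_1}+t^{-\alpha\eta/4}\big),\qquad 1\le t\le n .
\end{equation}

Let $(u,A)$ be a limit given by Lemma 4.1, part (1). It satisfies (\ref{last}) with $\psi$ in place of $\psi_n$, for all $t\ge1$. Similarly $\varphi-\psi$ satisfies (\ref{Th}), and therefore has a limit $\Theta_\infty$ in $L^1(B)$ as $t\to\infty$. With $y=e^{i\Theta_\infty}w_+$, the difference $e^{-i\psi}w_+-e^{-i\varphi}y$ tends to zero in $L^2$ by (\ref{hol}). Lemma 4.1, part (2), then gives (\ref{conv}) and the statements on the charge and the energy.

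Finally, if $\omega^{-\sigma}(\nabla A_+,\dot A_+)\in L^2$, then $\|S_\lambda\partial A_0\|_2\le C\lambda^\sigma$. In that case $h_0$ is bounded by a negative power of $t$, and so is $\|u-u_a\|_2$ by (\ref{last}). \eop

\end{document}
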